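\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\oo}{\mathcal O}
\newcommand{\pp}{\mathcal P}
\newcommand{\kk}{\mathcal K}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\db}{\bar\partial}
\newcommand{\Xo}{X^{\circ}}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sEnd}{\mathcal End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Pic}{Pic}
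\DeclareMathOperator{\real}{real}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\title[Locally free resolutions on hyperk\"ahler manifolds]
{Locally free resolutions on hyperk\"ahler manifolds without subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we prove that every coherent analytic sheaf on a compact
hyperk\"ahler manifold of $K3^{[n]}$ type with trivial Picard group has a
finite global locally free resolution, although such a manifold contains no
proper subvariety of positive dimension. We also prove that its coherent
derived category is the bounded derived category of vector bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact complex manifold. We say that $X$ has the
\emph{resolution property} if every coherent sheaf on $X$ is a quotient of a
holomorphic vector bundle. By the syzygy theorem, every coherent sheaf then
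has a finite locally free resolution. This is the property which Borel and
Serre \cite{BoSe} use to extend Chern classes from vector bundles to coherent
sheaves.

\medskip
On a projective manifold the resolutions come from an ample line bundle, and
on a smooth separated algebraic variety they come from divisors. A general
compact complex manifold has neither. It is therefore remarkable that the
following holds in dimension two.

\medskip
\textbf{Theorem} (Schuster \cite{Sc}).
\textit{Every compact complex surface has the resolution property.}

\medskip
The proof rests on two facts special to surfaces: reflexive sheaves are
locally free, and $H^{2}$ is the top cohomology group. In higher dimension
the statement is false.

\medskip
\textbf{Theorem} (Voisin \cite{Vo}).
\textit{On a very general complex torus of dimension at least three, the
ideal sheaf of a point has no finite locally free resolution.}

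\medskip
For this reason, theories of Chern classes for coherent analytic sheaves are
built without resolutions. Grivaux \cite{Gr} uses modifications and induction
on the dimension to obtain classes in rational Deligne cohomology, and
Bismut, Shen and Wei \cite{BSW} use superconnections to obtain classes in
Bott--Chern cohomology. These works leave open the question of which
manifolds have resolutions. A related question is whether the derived
category $D^{b}_{\mathrm{coh}}(X)$ of complexes with bounded coherent
cohomology is the derived category of $\Coh X$. For surfaces, this was proved
by Bondal and Van den Bergh \cite[\S\,5]{BV}.

\medskip
Voisin's tori contain no proper subvariety of positive dimension, and one
could expect that this alone rules out the resolution property in dimension
at least three. Conjecturally, a compact K\"ahler manifold of dimension at
least two without such subvarieties is a torus or a hyperk\"ahler manifold
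(see \cite{CDV}). The standard examples of the second kind are the very
general deformations of the Hilbert scheme of $n$ points on a $K3$ surface
\cite{Ve4}. Recall that a compact K\"ahler manifold deformation equivalent to
this Hilbert scheme is said to be of \emph{$K3^{[n]}$ type}. It has dimension
$2n$, and its Picard group is trivial outside a countable union of
hypersurfaces in the $21$-dimensional deformation space. Our main result is
that these manifolds behave like surfaces and not like tori.

\begin{theorem}\label{main}
Let $X$ be a manifold of $K3^{[n]}$ type, $n\geq 2$, with $\Pic X=0$.
\begin{enumerate}
\item[(i)] Every coherent sheaf on $X$ has a locally free resolution of
length at most $2n$.
\item[(ii)] The functors
$D^{b}(\Vect X)\to D^{b}(\Coh X)\to D^{b}_{\mathrm{coh}}(X)$ are
equivalences. In particular, every perfect complex on $X$ is
quasi-isomorphic to a bounded complex of vector bundles.
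\item[(iii)] The natural map from the Grothendieck group of vector bundles on
$X$ to that of coherent sheaves is an isomorphism.
\item[(iv)] Let $x\in X$ and let $M$ be a finitely generated
$\oo_{X,x}$-module which is locally free on the punctured spectrum. Then, up
to free summands, $M$ is the stalk of a coherent sheaf on $X$ which is
locally free outside $x$.
\end{enumerate}
\end{theorem}

To our knowledge, these are the first manifolds of dimension greater than two
without subvarieties for which the resolution property is established. By
(iii), the formula of Borel and Serre defines Chern classes of coherent
sheaves on $X$ in integral Deligne cohomology. They lift the classes of
\cite{Gr}, since the latter satisfy the Whitney formula. Assertion (iv)
contrasts with the case of Voisin's tori, where all reflexive sheaves are
locally free.

\medskip
Our substitute for an ample line bundle is a family of twisted vector bundles
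$U_{y}$ on $X$, constructed by Markman \cite{Ma}. It is parametrized by a
second hyperk\"ahler manifold $Y$ and defines a Fourier--Mukai equivalence
$\Phi$. Our substitute for Serre's vanishing theorem is the following
(Theorem \ref{gv}).

\medskip
\textbf{Theorem.}
\textit{Let $P$ be a perverse coherent sheaf on $X$ for the middle
perversity, with the twist opposite to that of the $U_{y}$. For all but
finitely many $y\in Y$, we have $H^{i}(X,P\otimes U_{y})=0$ for $i\neq n$.}

\medskip
The proof follows the idea of Green and Lazarsfeld \cite{GL} of
differentiating with respect to $y$. It requires some Hodge theory for stable
reflexive sheaves. We make no assumption on the behaviour of their curvature
at the singular points, because the curvature cancels in a Bochner formula of
Verbitsky \cite{Ve6}.

\medskip
It follows that, for a vector bundle $W$ on $Y$, the functor
$\Phi^{-1}(W\otimes\Phi(\,\cdot\,))$ is exact on perverse sheaves. For
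suitable $W$, and after a generic twist, it makes the singularities of a
perverse sheaf milder by one unit of Tor-amplitude. Moreover $\oo_{Y}$, which
corresponds to the identity functor, has a two-term resolution by such
bundles. After at most $2n$ steps, we reach a complex of vector bundles.

\medskip
The argument applies to any hyperk\"ahler manifold which has a Fourier--Mukai
partner in the sense of Definition \ref{pair}, see Theorem \ref{general}. The
absence of subvarieties is used throughout, and we do not treat
non-projective manifolds with nontrivial Picard group. Hyperholomorphic
kernels for other deformation types appear in \cite{DWZ} and \cite{HS}, but
we make no claim about these types. Very general deformations of generalized
Kummer varieties do contain subvarieties \cite{KV}.

\medskip
The article is organized as follows. Part \ref{HK} collects the facts we need
from hyperk\"ahler geometry. Part \ref{Hodge} contains the analytic argument,
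which is applied in Part \ref{GV} to prove generic vanishing. The resolutions
are constructed in Part \ref{Res}. The definition and the formal properties
of perverse coherent sheaves are given in Appendix \ref{App}.

\section{Notations and conventions}

\textit{Hyperk\"ahler manifolds}

\medskip
A hyperk\"ahler manifold is compact, simply connected, of complex dimension
$2n\geq 4$, and comes with a metric of holonomy $Sp(n)$. Its complex
structure $I$ is part of a parallel quaternionic triple $I,J,IJ$. We write
$\omega_{I},\omega_{J}$ for the K\"ahler forms and $\sigma$ for the
holomorphic symplectic form. The group $SU(2)$ of unit quaternions acts on
differential forms and on cohomology. A hermitian metric on a holomorphic
bundle, defined over an open subset, is \emph{hyperholomorphic} if its
curvature is $SU(2)$-invariant. Such a metric is Hermite--Einstein with
constant zero. Stability means slope stability. The words ``almost all'' mean
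``all but finitely many''.

\medskip
\textit{Twisted sheaves}

\medskip
For $\gamma\in H^{2}(X,\oo_{X}^{*})$, we denote by $D(X,\gamma)$ the derived
category of complexes of $\gamma$-twisted $\oo_{X}$-modules with bounded
coherent cohomology, and we put $D(X)=D^{b}_{\mathrm{coh}}(X)$. Sheaves are
untwisted unless otherwise stated. Tensor products and restrictions of
complexes are derived, and $K^{\vee}$ is the derived dual of $K$.

\medskip
\textit{Amplitude}

\medskip
We write $K(x)$ for the derived fibre of $K$ at $x$. We say that $K$ has
\emph{amplitude} in $[a,b]$ at $x$ if $H^{i}(K(x))=0$ for $i\notin[a,b]$.
This means that, near $x$, $K$ is a complex of free modules placed in these
degrees. The local cohomology of $\oo_{X}$ at a point is concentrated in
degree $2n$. Hence, if $K$ is untwisted and has amplitude $\geq a$ at the
points of a finite set $Z$, then $H^{i}_{Z}(X,K)=0$ for $i<a+2n$, and
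\begin{equation}\label{restr}
H^{i}(X,K)\to H^{i}(X\setminus Z,K)\ \text{ is }
\begin{cases}
\text{injective}&\text{for } i<a+2n,\\
\text{bijective}&\text{for } i<a+2n-1.
\end{cases}
\end{equation}

\section{Generic hyperk\"ahler manifolds and their partners}\label{HK}

\subsection{Generic manifolds}

\begin{definition}
A hyperk\"ahler manifold $X$ is \emph{generic} if every proper analytic
subset of $X$ is finite, $H^{2}(X,\Q)$ contains no nonzero Hodge class, and
all Hodge classes in $H^{4}(X,\Q)$ are $SU(2)$-invariant.
\end{definition}

On a generic manifold, every coherent sheaf is locally free outside a finite
set and has degree zero. Outside a larger finite set, it has a filtration by
subbundles whose graded pieces are restrictions of stable reflexive sheaves.
The next lemma is due to Verbitsky \cite{Ve2, Ve5}. We recall the argument.

\begin{lemma}\label{metric}
Let $F$ be a stable reflexive sheaf on a generic manifold $X$. On the locus
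$\Xo$ where it is locally free, $F$ has a hyperholomorphic metric. For this
metric, local sections of $F$ are locally bounded on $X$.
\end{lemma}

\begin{proof}
By Bando and Siu \cite[Theorems 2 and 3]{BS}, there is a metric with locally
bounded sections whose curvature $\Theta$ is primitive and square integrable.
Write $\Theta=\Theta_{0}+\Theta_{1}$ with $J^{*}\Theta_{0}=\Theta_{0}$ and
$J^{*}\Theta_{1}=-\Theta_{1}$. Then $\Theta_{0}$ is $SU(2)$-invariant, and
$\Theta_{1}$ has type $(2,0)+(0,2)$ for $J$. Put
$\Omega=\omega_{I}^{2n-2}-\omega_{J}^{2n-2}$. By the pointwise Hodge--Riemann
relations for $I$ and $J$, the form $\tr(\Theta\wedge\Theta)\wedge\Omega$ is
a nonzero constant times $|\Theta_{1}|^{2}\,d\mathrm{vol}$.

Near a singular point, $\Omega$ has a primitive which vanishes at this point.
Cutting off these primitives, we get uniformly bounded closed forms
$\Omega_{\delta}$ with compact support in $\Xo$, which are cohomologous to
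$\Omega$ on $X$ and converge pointwise to $\Omega$ on $\Xo$. The integral of
$\tr(\Theta\wedge\Theta)\wedge\Omega_{\delta}$ is a multiple of
$\ch_{2}(F)\cdot[\Omega]$. This number is zero, since the Hodge class
$\ch_{2}(F)$ is $SU(2)$-invariant. In the limit we obtain $\Theta_{1}=0$.
\end{proof}

\subsection{Fourier--Mukai partners}

Let $X$ and $Y$ be hyperk\"ahler manifolds of dimension $2n$. Let
$\alpha\in H^{2}(X,\oo^{*}_{X})$ and $\beta\in H^{2}(Y,\oo^{*}_{Y})$, and let
$U$ be an $\alpha\boxtimes\beta$-twisted vector bundle on $X\times Y$. We
denote its restrictions to $X\times\{y\}$ and $\{x\}\times Y$ by $U_{y}$ and
$U_{x}$.

\begin{definition}\label{pair}
We say that $X$ and $Y$ are \emph{Fourier--Mukai partners} with kernel $U$
if:
\begin{enumerate}
\item[(a)] $X$ and $Y$ are generic, and their second Betti numbers are at
least $4$.
\item[(b)] All the bundles $\sHom(U_{y},U_{y'})$ on $X$ and
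$\sHom(U_{x},U_{x'})$ on $Y$ have hyperholomorphic metrics. In particular,
they are polystable.
\item[(c)] The convolutions of $U$ with $U^{*}$, on $X\times X$ and on
$Y\times Y$, are isomorphic to $\oo_{\Delta}[-2n]$, where $\Delta$ is the
diagonal.
\end{enumerate}
\end{definition}

These conditions are preserved if we exchange $X$ and $Y$, or $U$ and
$U^{*}$. Let $p_{X},p_{Y}$ be the projections of $X\times Y$. By (c), the
functors
\[
\Phi(K)=Rp_{Y*}(p_{X}^{*}K\otimes U)[n],\qquad
\Psi(L)=Rp_{X*}(p_{Y}^{*}L\otimes U^{*})[n]
\]
are mutually inverse equivalences between $D(X,\alpha^{-1})$ and
$D(Y,\beta)$, and $\Phi(U_{y}^{*})\simeq\oo_{y}[-n]$. Likewise, $U_{y}$ is
the image of $\oo_{y}$ under an equivalence. Thus $\sHom(U_{y},U_{y'})$ is
acyclic for $y\neq y'$, and there is an isomorphism of algebras
\begin{equation}\label{ext}
\textstyle\bigwedge^{\bullet}T_{y}Y\simeq H^{\bullet}(X,\sEnd\, U_{y}),
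\end{equation}
given in degree one by the Kodaira--Spencer map. The same statements hold for
the $U_{x}$.

\subsection{Manifolds of $K3^{[n]}$ type}

\begin{lemma}\label{pic}
A manifold $X$ of $K3^{[n]}$ type with $\Pic X=0$ is generic, for any of its
hyperk\"ahler metrics.
\end{lemma}

\begin{proof}
Let $V=H^{2}(X,\Q)$, with its Beauville--Bogomolov form. It has dimension
$23$. By \cite{LL, Ve3}, the Lie algebra $\mathfrak g=\mathfrak{so}(V)$ acts
on $H^{*}(X,\Q)$, and $\mathfrak g_{\mathbb R}$ contains the Lie algebra of
$SU(2)$ for every hyperk\"ahler metric. The Hodge decomposition is the
eigenspace decomposition of
$\sigma\wedge\bar\sigma\in\bigwedge^{2}V_{\C}=\mathfrak g_{\C}$. Let
$\mathfrak h\subset\mathfrak g$ be the annihilator of a Hodge class, so that
$\sigma\wedge\bar\sigma\in\mathfrak h_{\C}$. We claim that
$\mathfrak h=\mathfrak g$.

An $\mathfrak h$-submodule of $V$ is a Hodge substructure, so either it or
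its orthogonal has type $(1,1)$. As $\Pic X=0$, the module $V$ is
irreducible. Hence $V_{\C}$ is a sum of Galois conjugate irreducible modules,
of dimension $1$ or $23$. In the first case, one of the $23$ weights vanishes
because $V$ is self-dual. Then all of them vanish, which is absurd. So
$V_{\C}$ is irreducible. The element $\sigma\wedge\bar\sigma$ defines a
grading
$\mathfrak h_{\C}=\mathfrak h_{-1}\oplus\mathfrak h_{0}\oplus\mathfrak h_{1}$,
with $\mathfrak h_{-1}\subset\bar\sigma\wedge H^{1,1}$ and
$\mathfrak h_{1}\subset\sigma\wedge H^{1,1}$. Since
$\mathfrak h_{0}\oplus\mathfrak h_{1}$ preserves $\C\sigma$, irreducibility
forces $\mathfrak h_{-1}\sigma=H^{1,1}$. Thus
$\mathfrak h_{-1}=\bar\sigma\wedge H^{1,1}$, and similarly
$\mathfrak h_{1}=\sigma\wedge H^{1,1}$. These two spaces generate
$\mathfrak g_{\C}$, which proves the claim.

So all Hodge classes are $SU(2)$-invariant for every metric. By
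\cite[Theorem 4.1]{Ve1}, every subvariety of $X$ is then trianalytic for
every metric. Such subvarieties persist in all deformations of $X$
\cite[Theorem 1.9]{SV}, and a very general deformation has no proper
subvariety of positive dimension \cite{Ve4}.
\end{proof}

We use the following theorem of Markman \cite[Lemma 5.7 and Theorem
8.4]{Ma}; see also \cite[\S\,1]{MSYZ}. For every $X$ of $K3^{[n]}$ type,
there exist a manifold $Y$ of the same type, a Hodge isometry
$H^{2}(X,\Q)\simeq H^{2}(Y,\Q)$, and a twisted vector bundle $U$ on
$X\times Y$ with the following property. The triple $(X,Y,U)$ is obtained
from the locally free kernel of a derived equivalence between two projective
Hilbert schemes by deformation along a chain of twistor lines of product
metrics, and along each line the projectivized bundle has a unitary
connection with $SU(2)$-invariant curvature.

\begin{proposition}\label{markman}
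If $\Pic X=0$, then $X$ and $Y$ are Fourier--Mukai partners with kernel $U$.
\end{proposition}

\begin{proof}
We have $\Pic Y=0$, so (a) follows from Lemma \ref{pic}. For (b) and (c) we
follow the argument used in the projective case in \cite[Theorem 2.3]{KK}.

Along each twistor line, we normalize $U$ to have trivial determinant. Its
twisting cocycle then consists of roots of unity, and $U$ carries a unitary
connection with invariant curvature. This connection induces hyperholomorphic
metrics on the bundles $\sHom(U_{y},U_{y'})$ and $\sHom(U_{x},U_{x'})$. This
gives (b), for the metrics of the last twistor line. The dimensions of the
cohomology groups of a hyperholomorphic bundle are constant along a twistor
line \cite[Corollary 8.1]{Ve2}. Therefore $\sHom(U_{y},U_{y'})$ is acyclic
for $y\neq y'$, and $h^{i}(\sEnd\, U_{y})=\binom{2n}{i}$.

We deduce (c) as in \cite{Br}. The convolution on $Y\times Y$ has amplitude
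in $[0,2n]$, and its support $\Delta$ has codimension $2n$. By the acyclicity
lemma it is of the form $G[-2n]$, where $G$ is a Cohen--Macaulay sheaf. The
fibres of $G$ along $\Delta$ have dimension one, and the trace gives a
surjection $G\to\oo_{\Delta}$. It is enough to prove that this map is
generically injective. If it is not, the scheme-theoretic support of $G$ has
a nonzero tangent vector $(v,0)$ at each point $(y,y)$. By base change and
duality, the identity of $U_{y}$ then extends to the first order deformation
of $U_{y}$ along $v$, so the Kodaira--Spencer class of $v$ is zero. We
integrate a local holomorphic vector field in the kernel of the
Kodaira--Spencer map. Since $h^{1}(\sEnd\, U_{y})$ is constant, we get an arc
along which $U_{y}$ is constant. This contradicts $\Hom(U_{y},U_{y'})=0$. The
argument on $X\times X$ is the same.
\end{proof}

\section{Hodge theory outside a finite set}\label{Hodge}

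In this section, $X$ is any hyperk\"ahler manifold, $Z$ is a finite subset,
and $\Xo=X\setminus Z$. Let $E$ be a reflexive sheaf on $X$ which is locally
free on $\Xo$. We assume that $E$ has a hyperholomorphic metric on $\Xo$ for
which its local sections are locally bounded on $X$.

\begin{theorem}\label{hodge}
Let $q<n$. If $H^{q}(\Xo,E)\neq 0$, then the cup-product
\[
H^{q}(\Xo,E)\otimes H^{q}(\Xo,E^{*})\longrightarrow H^{2q}(\Xo,\oo_{X})
\]
is not zero.
\end{theorem}

For $Z=\emptyset$, this follows from Verbitsky's Lefschetz theorem for
multiplication by $\bar\sigma$ \cite{Ve2}. In general we use a family of
weights, in the spirit of \cite{AV} and \cite{Oh}. Let $r$ be a smooth
positive function on $\Xo$, equal near $Z$ to the distance to $Z$. For small
$\delta$, let $\chi_{\delta}$ be a cut-off function equal to $0$ for
$r\leq\delta$ and to $1$ for $r\geq 2\delta$, with
$|d\chi_{\delta}|\leq C/r$. For $0\leq t\leq 1$, we denote by
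$\|\cdot\|_{t}$ the $L^{2}$ norm with weight $e^{-t/r}$, and by $\db^{*}_{t}$
the corresponding formal adjoint. We put $D_{t}=\db+\db_{t}^{*}$.

\subsection{The basic estimate}

Let $(\zeta_{j})$ be a unitary frame of $(1,0)$-forms and let $\iota_{j}$ be
the adjoint of $\bar\zeta_{j}\wedge$. Consider a hermitian holomorphic bundle
with curvature $\Theta=\sum\Theta_{jk}\,\zeta_{j}\wedge\bar\zeta_{k}$. Since
$X$ is Ricci-flat, the Dolbeault Laplacian on $(0,q)$-forms with values in
this bundle is
\begin{equation}\label{weitz}
\square=\tfrac12\nabla^{*}\nabla+c(\Theta),\qquad
c(\Theta)=\sum_{j,k}\Theta_{jk}\,\bar\zeta_{k}\wedge\iota_{j}
-\tfrac12\sum_{j}\Theta_{jj}.
\end{equation}
The same connection is integrable for the complex structure $-I$, and its
Dolbeault Laplacian $\square'$ for $-I$ satisfies the same formula. The
operator $J$ is a parallel isometry which carries $I$ to $-I$. Hence
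$J^{-1}\square'J=\frac12\nabla^{*}\nabla+c(J^{*}\Theta)$, and on forms with
compact support we obtain the inequality
\begin{equation}\label{bochner}
\square\geq c(\Theta-J^{*}\Theta).
\end{equation}
This is the mechanism of the vanishing theorem of \cite{Ve6}.

\begin{lemma}\label{estimate}
Let $q<n$. There exist a compact set $X_{0}\subset\Xo$ and a constant $C$
such that, for all $t\in[0,1]$ and all $E$-valued $(0,q)$-forms $u$ with
compact support in $\Xo$,
\[
\|u/r\|_{t}^{2}+t\,\|u/r^{3/2}\|^{2}_{t}\leq
C\Bigl(\|D_{t}u\|_{t}^{2}+\int_{X_{0}}|u|^{2}\Bigr).
\]
\end{lemma}

\begin{proof}
Multiply the metric of $E$ by $e^{\psi}$, where
$\psi=f(r)=-t/r+\varepsilon\log r$ and $0<\varepsilon\leq 1$. The curvature
of the original metric is fixed by $J^{*}$. So the right-hand side of
\eqref{bochner} is $-c(\theta)$, where
$\theta=\partial\db\psi-J^{*}\partial\db\psi$.

Up to a positive constant, the value of the hermitian form $\theta$ on a real
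vector $v$ is the sum of the values of the Hessian of $\psi$ on $v$, $Iv$,
$Jv$ and $IJv$. For a flat metric, its eigenvalues are therefore
\[
\lambda=\frac{4f'}{r}=\frac{4t}{r^{3}}+\frac{4\varepsilon}{r^{2}},\qquad
\lambda'=f''+\frac{3f'}{r}=\frac{t}{r^{3}}+\frac{2\varepsilon}{r^{2}},
\]
with multiplicities $2n-2$ and $2$. For our metric the same holds near $Z$,
up to an error $O(r^{2}\lambda)$. An eigenvalue of $-c(\theta)$ on
$(0,q)$-forms is half the trace of $\theta$ minus the sum of $q$ eigenvalues
of $\theta$. Up to the same error, it is at least
\[
(n-1)\lambda+\lambda'-q\lambda\geq\lambda'\geq\lambda/4 .
\]

We apply \eqref{bochner} to $r^{-\varepsilon/2}u$. Conjugation by
$r^{\varepsilon/2}$ transforms the operator $\db+\db^{*}$ for the weight
$e^{\psi}$ into $D_{t}$ plus a term of order zero and size
$O(\varepsilon/r)$. Thus
\[
2\|D_{t}u\|_{t}^{2}+C_{1}\varepsilon^{2}\|u/r\|_{t}^{2}\geq
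c_{1}\bigl(t\,\|u/r^{3/2}\|_{t}^{2}+\varepsilon\|u/r\|_{t}^{2}\bigr)
-C_{1}\int_{X_{0}}|u|^{2},
\]
where $c_{1}>0$, $C_{1}$ and $X_{0}$ do not depend on $t$ and $\varepsilon$.
We conclude by fixing $\varepsilon<c_{1}/(2C_{1})$.
\end{proof}

\subsection{Harmonic forms}

\begin{lemma}\label{growth}
For $q<n$, every class in $H^{q}(\Xo,E)$ has a Dolbeault representative whose
norm is $O(r^{-k})$ for some $k$.
\end{lemma}

\begin{proof}
For $q=0$, sections extend to $X$ and are bounded. For $q>0$, it suffices to
find such a representative on a small punctured ball $B^{\circ}$ around each
point of $Z$, and then to modify a global representative by an exact form.

We dualize a free resolution of $E^{*}$ on the ball. This gives a complex
\[
0\to E\to L^{0}\xrightarrow{\,d\,}L^{1}\xrightarrow{\,d\,}\cdots
\]
with $L^{i}$ free, which is exact on $B^{\circ}$. We have
$H^{j}(B^{\circ},\oo)=0$ for $0<j<2n-1$. So the class is the iterated
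coboundary of a holomorphic section $s$ of $L^{q}$ with $ds=0$, and $s$
extends to the ball. Let $\tau=d^{*}(dd^{*}+d^{*}d)^{-1}$ be the pointwise
splitting, in positive degrees, for the euclidean metrics. Up to sign, the
class is represented by $(\db\circ\tau)^{q}s$. By the \L ojasiewicz
inequality, $\tau$ and its derivatives have polynomial growth, so this form
has polynomial growth for the metric of $L^{0}$. By the same inequality, a
unit vector of $E\subset L^{0}$ is a combination of fixed generators of $E$
with coefficients of polynomial growth. These generators are bounded for the
hyperholomorphic metric, and the lemma follows.
\end{proof}

\begin{lemma}\label{harmonic}
If $q<n$ and $H^{q}(\Xo,E)\neq0$, there is a nonzero $E$-valued $(0,q)$-form
$h$ on $\Xo$ such that $D_{0}h=0$ and $h/r\in L^{2}$.
\end{lemma}

\begin{proof}
Fix $t>0$. Let $\mathcal H_{t}$ be the completion of the space of
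$(0,q)$-forms with compact support for the norm
$(\|u\|_{t}^{2}+\|D_{t}u\|_{t}^{2})^{1/2}$. Lemma \ref{estimate} holds on
$\mathcal H_{t}$. Together with Rellich's theorem, it shows that
$\mathcal H_{t}$ embeds compactly in the weighted $L^{2}$ space.

Suppose that $D_{t}$ is injective on $\mathcal H_{t}$. Then
$\|D_{t}u\|_{t}$ is an equivalent norm. Let $a$ be a $\db$-closed
$(0,q)$-form of polynomial growth. There is a smooth $w\in\mathcal H_{t}$
such that $\langle D_{t}w,D_{t}u\rangle_{t}=\langle a,u\rangle_{t}$ for all
$u\in\mathcal H_{t}$. Put $g=\min(1/r,m)$, so that $|dg|\leq Cg/r$. Taking
$u=g^{2}w$, we get
\[
\|D_{t}(gw)\|_{t}^{2}
=\operatorname{Re}\langle a,g^{2}w\rangle_{t}+\|[D_{t},g]w\|_{t}^{2}
\leq\|a/r^{2}\|_{t}\|w\|_{t}+C\|gw/r\|_{t}^{2}.
\]
Near $Z$, the function $r^{-2}$ is negligible compared with $tr^{-3}$. So, by
Lemma \ref{estimate}, the last term is at most
$\frac12\|D_{t}(gw)\|_{t}^{2}+C'$, where $C'$ does not depend on $m$. Thus
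$\|D_{t}(gw)\|_{t}$ and $\|gw/r\|_{t}$ stay bounded as $m\to\infty$, and
$\|(D_{t}w)/r\|_{t}$ is finite.

The form $v=\db_{t}^{*}\db w=a-\db\,\db_{t}^{*}w$ is $\db$-closed. Hence
\[
\|\chi_{\delta}v\|_{t}^{2}
=\langle\db w,2\chi_{\delta}\,\db\chi_{\delta}\wedge v\rangle_{t}
\leq C\,\|\mathbf 1_{\{r\leq2\delta\}}(\db w)/r\|_{t}\,\|\chi_{\delta}v\|_{t}.
\]
Letting $\delta\to0$, we find $v=0$. So $a$ is exact, and $H^{q}(\Xo,E)=0$ by
Lemma \ref{growth}. This contradicts the hypothesis.

For each $t>0$, there is therefore a nonzero $h_{t}\in\mathcal H_{t}$ with
$D_{t}h_{t}=0$. By Lemma \ref{estimate}, we can normalize it by
$\int_{X_{0}}|h_{t}|^{2}=1$, and then $\|h_{t}/r\|_{t}$ is bounded
independently of $t$. By interior elliptic estimates, a sequence of such
forms with $t\to 0$ converges smoothly on compact subsets of $\Xo$. The limit
is nonzero, and it has the required properties by Fatou's lemma.
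\end{proof}

\subsection{Proof of Theorem \ref{hodge}}

Let $h$ be given by Lemma \ref{harmonic}. The antilinear Hodge star and the
trivialization $\sigma^{n}$ of the canonical bundle send $E$-valued
$(0,q)$-forms to $E^{*}$-valued $(0,2n-q)$-forms. This operator commutes with
$\square$. Multiplication by $\bar\sigma^{n-q}$ is a pointwise isomorphism
from $(0,q)$-forms to $(0,2n-q)$-forms. By \eqref{weitz}, it also commutes
with $\square$. Indeed, $\bar\sigma$ is parallel and the invariant $2$-forms
are the elements of $\mathfrak{sp}(n)$, so that $c(\Theta)$ is a derivation
which kills $\bar\sigma$.

We thus obtain an $E^{*}$-valued $(0,q)$-form $h'$ such that
\[
\square h'=0,\qquad h'/r\in L^{2},\qquad
\int_{\Xo}h\wedge h'\wedge\bar\sigma^{n-q}\wedge\sigma^{n}\neq0 .
\]
The first condition gives
$\|\chi_{\delta}D_{0}h'\|_{0}\leq C\|\,|d\chi_{\delta}|\,h'\|_{0}$, and the
right-hand side tends to zero by the second one. So $h'$ is $\db$-closed.

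Near each point of $Z$, we can write $\bar\sigma=\db\eta$ with $\eta=O(r)$.
The forms $\bar\sigma_{\delta}=\bar\sigma-\db((1-\chi_{\delta})\eta)$ are
$\db$-closed, uniformly bounded, compactly supported in $\Xo$, and converge
pointwise to $\bar\sigma$. Suppose that the scalar form $h\wedge h'$ is
$\db$-exact on $\Xo$. As $n-q\geq1$, Stokes' formula gives
$\int h\wedge h'\wedge\bar\sigma_{\delta}^{n-q}\wedge\sigma^{n}=0$. Since
$h\wedge h'$ is integrable, we get a contradiction as $\delta\to0$. \qed

\section{Generic vanishing}\label{GV}

From now on, $X$ and $Y$ are Fourier--Mukai partners with kernel $U$. We use
the perverse $t$-structure $(\pD^{\leq0},\pD^{\geq0})$ of Appendix \ref{App},
and its heart $\pp(X,\gamma)$.

\subsection{Vanishing for one complex}

\begin{theorem}\label{gv}
Let $K\in\pD^{[a,b]}(X,\alpha^{-1})$. For almost all $y\in Y$,
\[
H^{i}(X,K\otimes U_{y})=0\qquad\text{for } i\notin[n+a,n+b].
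\]
\end{theorem}

\begin{proof}
By Serre duality and the symmetry between $U$ and $U^{*}$, it is enough to
prove the vanishing for $i<n$ when $K\in\pD^{\geq0}$. By \eqref{restr}, we
may replace $X$ by $\Xo=X\setminus Z$, for any finite set $Z$.

Fix $y_{0}\in Y$. The complex $K$ is a direct summand of
$(K\otimes U_{y_{0}})\otimes U_{y_{0}}^{*}$, and $K\otimes U_{y_{0}}$ is
untwisted. For suitable $Z$, the cohomology sheaves of $K\otimes U_{y_{0}}$
on $\Xo$ lie in nonnegative degrees and are iterated extensions of
restrictions of stable reflexive sheaves, all locally free on $\Xo$. Let $F$
be one of these stable sheaves, and put $G=F\otimes U_{y_{0}}^{*}$. It
suffices to show that $H^{i}(\Xo,G\otimes U_{y})=0$ for $i<n$ and almost all
$y$.

The complex $K'=(\tau_{\leq n-1}G^{\vee})^{\vee}$ agrees with $G$ on $\Xo$
and has amplitude $\geq1-n$. By \eqref{restr},
\[
H^{i}(X,K'\otimes U_{y})\simeq H^{i}(\Xo,G\otimes U_{y})
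\qquad\text{for } i<n.
\]
For almost all $y$, the cohomology sheaves of $\Phi(K')$ are locally free
near $y$. Fix such a point. Every class in $H^{i}(X,K'\otimes U_{y})$ then
extends to first order in all directions of $T_{y}Y$. It is thus annihilated
by all the Kodaira--Spencer classes $\kappa\in H^{1}(X,\sEnd\, U_{y})$.

Let $i<n$, $\xi\in H^{i}(\Xo,G\otimes U_{y})$ and
$\xi'\in H^{i}(\Xo,G^{*}\otimes U_{y}^{*})$. Contracting $G$ with $G^{*}$, we
get a class $\xi\xi'\in H^{2i}(\Xo,\sEnd\, U_{y})$, and
$\kappa(\xi\xi')=(\kappa\xi)\xi'=0$ for all $\kappa$. We have $2i\leq2n-2$.
So, by \eqref{restr}, the class $\xi\xi'$ extends to $X$, and the relations
$\kappa(\xi\xi')=0$ hold on $X$. By \eqref{ext}, $\xi\xi'$ is an element of
$\bigwedge^{2i}T_{y}Y$ whose product with every vector is zero. Since
$2i<2n$, it vanishes, and so does its trace.

By Lemma \ref{metric} and condition (b), the sheaf
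$E=G\otimes U_{y}=F\otimes\sHom(U_{y_{0}},U_{y})$ satisfies the hypotheses of
Part \ref{Hodge}. We have just shown that its cup-product in degree $i$ is
zero. By Theorem \ref{hodge}, $H^{i}(\Xo,E)=0$.
\end{proof}

\begin{corollary}\label{exact}
The four transforms with kernels $U[n]$ and $U^{*}[n]$, from $X$ to $Y$ and
from $Y$ to $X$, preserve perverse sheaves.
\end{corollary}

\begin{proof}
By symmetry it suffices to treat $\Phi$. Let $P$ be perverse. The fibre of
$\Phi(P)$ at $y$ is $R\Gamma(X,P\otimes U_{y})[n]$. For almost all $y$, it is
concentrated in degree zero by Theorem \ref{gv}. The complexes $P$ and
$P^{\vee}$ have no cohomology sheaves in negative degrees. So, by Serre
duality, this fibre lies in degrees $[-n,n]$ for all $y$.
\end{proof}

\subsection{Vanishing in families}

To produce vector bundles, we need one twist which works for all the members
of a family.

\begin{proposition}\label{uniform}
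Let $\kk$ be a perfect complex on $X\times X$, twisted by a class pulled back
from the first factor. Suppose that its restriction $\kk_{x}$ to
$\{x\}\times X$ lies in $\pD^{[a,b]}$ for every $x$. Then there is a nonzero
vector bundle $B$ on $X$ such that, for every $x\in X$,
\[
H^{i}(X,\kk_{x}\otimes B)=0\qquad\text{for } i\notin[n+a,n+b].
\]
\end{proposition}

\begin{proof}
Let $\Sigma\subset X\times Y\times Y$ be the set of triples $(x,y_{1},y_{2})$
for which the conclusion fails at $x$ with
$B=U_{y_{1}}\otimes U_{y_{2}}^{*}$. It is a closed analytic set by
semicontinuity. By Theorem \ref{gv} for $U$ and for $U^{*}$, both projections
$\Sigma\to X\times Y$ have finite fibres. We must show that $\Sigma$ does not
map onto $Y\times Y$.

Suppose that an irreducible component $\Sigma_{0}$ does. It has dimension
$4n$, so both projections $\Sigma_{0}\to X\times Y$ are finite and
surjective. As $X$ and $Y$ have no proper subvarieties of positive dimension,
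$X\times Y$ contains no divisor. It is also simply connected. By purity of
the branch locus, the normalization of $\Sigma_{0}$ maps isomorphically onto
$X\times Y$ under both projections. Thus $\Sigma_{0}$ is the set of points
$(x,y,f_{x}(y))$, for a holomorphic family of automorphisms $f_{x}$ of $Y$.
Since $H^{0}(Y,T_{Y})=0$, this family is constant. The image of $\Sigma_{0}$
in $Y\times Y$ is then a graph, which is a contradiction.
\end{proof}

\section{Construction of the resolutions}\label{Res}

By Proposition \ref{markman}, Theorem \ref{main} is a special case of the
following statement.

\begin{theorem}\label{general}
Assertions \emph{(i)--(iv)} of Theorem \ref{main} hold for every
hyperk\"ahler manifold $X$ which has a Fourier--Mukai partner in the sense of
Definition \ref{pair}.
\end{theorem}

In \S\,\ref{amp} we resolve complexes of perverse sheaves, up to a twist. In
\S\,\ref{yon} we show that every object of $D(X)$ is such a complex. We
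conclude in \S\,\ref{fin}.

\subsection{Reduction of the amplitude}\label{amp}

\begin{lemma}\label{W}
Let $Z\subset X$ be finite. There is an exact sequence of vector bundles
\[
0\to A\to W\to\oo_{Y}\to0
\]
on $Y$ such that $H^{0}(Y,\sHom(U_{x},U_{x'})\otimes W)=0$ whenever $x$ or
$x'$ lies in $Z$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of isomorphism classes of stable vector bundles
$A$ on $Y$ with $H^{1}(Y,A)\neq0$. It contains $T_{Y}$, and
$h^{1}(T_{Y})=b_{2}(Y)-2\geq2$. We claim that some $A\in\mathcal S$ is not a
direct summand of $\sEnd\, U_{z}$ for any $z\in Z$.

Suppose the contrary. Then $\mathcal S$ is finite. The multiplicity
$m_{A}(x)=\dim\Hom(A,\sEnd\, U_{x})$ is upper semicontinuous in $x$. Since
$\sEnd\, U_{x}$ is polystable,
\[
\sum_{A\in\mathcal S}m_{A}(x)\,h^{1}(A)=h^{1}(\sEnd\, U_{x})=2n.
\]
So each $m_{A}$ is constant, and it is positive by our assumption. The spaces
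$\Hom(A,\sEnd\, U_{x})$ therefore form a nonzero vector bundle $M_{A}$ on
$X$. The Kodaira--Spencer and evaluation maps give
\[
T_{X}\simeq R^{1}p_{X*}\,\sEnd\, U\simeq
\bigoplus_{A\in\mathcal S}H^{1}(Y,A)\otimes M_{A}.
\]
As $h^{1}(T_{Y})\geq 2$, this contradicts the stability of $T_{X}$, and the
claim is proved.

Choose such an $A$, and let $W$ be the extension defined by a nonzero class
$e\in H^{1}(Y,A)$. Put $H=\sHom(U_{x},U_{x'})$, with $x$ or $x'$ in $Z$. If
$H\otimes A$ had a nonzero section, $A$ would be a direct summand of the
polystable bundle $H^{*}$. For $x\neq x'$ this is impossible because $H^{*}$
is acyclic, and for $x=x'$ it is excluded by the choice of $A$. Therefore
$H^{0}(H\otimes W)$ is the kernel of $H^{0}(H)\to H^{1}(H\otimes A)$. For
$x\neq x'$, the source is zero. For $x=x'$, it is spanned by the identity,
whose image $\mathrm{id}\otimes e$ has nonzero trace.
\end{proof}

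\begin{remark}
The lemma fails for a very general torus of dimension at least three and its
Poincar\'e bundle. There $\sEnd\, U_{x}$ is trivial, and the trivial bundle
is the only stable bundle with $H^{1}\neq0$.
\end{remark}

\begin{proposition}\label{reduction}
Let $\gamma$ be a power of $\alpha$, and let $\bP$ be a bounded complex of
objects of $\pp(X,\gamma)$. There is a nonzero vector bundle $B$ such that
$\bP\otimes B$ is isomorphic, in $D^{b}(\pp(X,\gamma))$, to a bounded complex
of $\gamma$-twisted vector bundles.
\end{proposition}

\begin{proof}
We may tensor with a twisted bundle at the beginning and with its dual at the
end. So we assume that $\gamma=\alpha^{-1}$.

For a vector bundle $V$ on $Y$, put $T_{V}(P)=\Psi(V\otimes\Phi(P))$. By
Corollary \ref{exact}, this is an endofunctor of $\pp(X,\alpha^{-1})$, exact
in $P$ and in $V$, and $T_{\oo}$ is the identity. By base change and the
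projection formula,
\begin{equation}\label{fibre}
T_{V}(P)(x)\simeq R\Gamma(X,N^{V}_{x}\otimes P)[n],\qquad
N_{x}^{V}=Rp_{X*}\bigl(U\otimes p_{Y}^{*}(U_{x}^{*}\otimes V)\bigr)[n].
\end{equation}
The $N_{x}^{V}$ are the restrictions of a twisted perfect complex on
$X\times X$. They are perverse by Corollary \ref{exact}, and their fibres are
\begin{equation}\label{fibre2}
N^{V}_{x}(z)\simeq R\Gamma(Y,\sHom(U_{x},U_{z})\otimes V)[n].
\end{equation}

Suppose that all the terms $P^{j}$ of $\bP$ have amplitude in $[-a,b]$
everywhere, where $0\leq a,b\leq n$. We argue by induction on $a+b$. If
$a+b=0$, the $P^{j}$ are vector bundles. Otherwise, let $Z$ be a finite set
outside which they are vector bundles, and let $A$ and $W$ be given by Lemma
\ref{W}.

Assume first that $a>0$, and let $V$ be $A$ or $W$. By \eqref{fibre2} and
Lemma \ref{W}, $N_{x}^{V}$ has amplitude in $[1-n,n]$ at the points of $Z$.
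So $N^{V}_{x}\otimes P^{j}$ has amplitude in $[1-n-a,n+b]$ on $Z$, in
$[-n,n]$ outside $Z$, and in $[0,0]$ at almost all points. This shows that
\[
N^{V}_{x}\otimes P^{j}\in\pD^{[1-a,b]}\qquad\text{for all } x\in X.
\]
We apply Proposition \ref{uniform} to the direct sum of these families over
$j$ and $V$. By \eqref{fibre}, we obtain a bundle $B_{1}$ such that all the
$T_{V}(P^{j}\otimes B_{1})$ have amplitude in $[1-a,b]$ everywhere. We have
an exact sequence of complexes of perverse sheaves
\[
0\to T_{A}(\bP\otimes B_{1})\to T_{W}(\bP\otimes B_{1})\to
\bP\otimes B_{1}\to0.
\]
Thus $\bP\otimes B_{1}$ is quasi-isomorphic to the cone of the first map, and
the induction hypothesis applies to this cone.

Assume now that $b>0$, and let $V$ be $A^{*}$ or $W^{*}$. By Serre duality
and Lemma \ref{W}, $N_{x}^{V}$ has amplitude in $[-n,n-1]$ on $Z$. As above,
we find $B_{1}$ such that the $T_{V}(P^{j}\otimes B_{1})$ have amplitude in
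$[-a,b-1]$. We conclude with the exact sequence
\[
0\to\bP\otimes B_{1}\to T_{W^{*}}(\bP\otimes B_{1})\to
T_{A^{*}}(\bP\otimes B_{1})\to0.\qedhere
\]
\end{proof}

\subsection{The derived category of perverse sheaves}\label{yon}

The ideal sheaf of a point is not perverse, so Proposition \ref{reduction}
does not yet apply to all coherent sheaves. We need an analogue of
Beilinson's theorem \cite{Be}. We use the realization functor and the notion
of Yoneda class recalled in Appendix \ref{App}.

\begin{lemma}\label{torsion}
Let $\gamma$ be a power of $\alpha$, let $P\in\pp(X,\gamma)$, and let $M$ be
a $\gamma$-twisted coherent sheaf with finite support. For $k\geq1$, every
morphism $\eta\colon P\to(M[-n])[k]$ is a Yoneda class.
\end{lemma}

\begin{proof}
Let $Z$ be the support of $M$. By Proposition \ref{reduction} applied to
$\oo_{Z}[-n]$, there is a bounded complex of vector bundles whose only
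cohomology sheaf is $\oo_{Z}\otimes B$, in degree $n$. The complex is exact
in higher degrees, so its sheaf of cycles in degree $n$ is locally free. We
get a presentation $E_{1}\to E_{0}\to\oo_{Z}\otimes B\to0$ by vector bundles.
Taking maximal minors, and then a tensor power, we obtain a vector bundle $V$
and a map $s\colon V\to\oo_{X}$ whose image $\mathcal I$ has cosupport $Z$
and annihilates $M$.

Let $\mathbf K$ be the Koszul complex of $s$. It is a complex of vector
bundles, hence a complex of perverse sheaves. Its ordinary cohomology sheaves
have finite support and lie in degrees $\leq 0$. So its cohomology objects in
$\pp(X)$ lie in degrees $\leq-n$, and the one of degree $-n$ is
$Q=(\oo_{X}/\mathcal I)[-n]$. We thus have morphisms
\[
\oo_{X}\longrightarrow\mathbf K\longrightarrow Q[n]
\]
in $D^{b}(\pp(X))$. The realization of their composition is the quotient map
$\oo_{X}\to\oo_{X}/\mathcal I$.

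By Lemma \ref{trace} and Proposition \ref{reduction}, we may assume that $P$
is isomorphic in $D^{b}(\pp(X,\gamma))$ to a complex $\bA$ of twisted vector
bundles. As $M$ has finite support, $\eta$ is represented by a morphism of
complexes $\bA\to M[k-n]$. This morphism factors as
\[
\bA\longrightarrow\bA\otimes\oo_{X}/\mathcal I\longrightarrow M[k-n].
\]
The first arrow is the realization of $\bA\to\bA\otimes Q[n]$. The second one
is a morphism of complexes of sheaves with finite support, so it is the
realization of a morphism of complexes of perverse sheaves. Hence $\eta$
comes from $D^{b}(\pp(X,\gamma))$.
\end{proof}

\begin{proposition}\label{beil}
The functor $\real\colon D^{b}(\pp(X))\to D(X)$ is an equivalence.
\end{proposition}

\begin{proof}
Let $P\in\pp(X)$ and $k\geq1$. We first show that every morphism
$\eta\colon P\to\oo_{X}[k]$ is a Yoneda class. By Lemma \ref{trace}, it is
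enough to prove this for
\[
\eta\otimes\mathrm{id}\colon P\otimes U_{y}^{*}\to U_{y}^{*}[k].
\]
The equivalences $\Phi$ and $\Psi$ preserve perverse sheaves, hence Yoneda
classes. Since $\Phi(U_{y}^{*})\simeq\oo_{y}[-n]$, the assertion follows from
Lemma \ref{torsion} applied to $Y$.

Let $V$ be a vector bundle. A morphism $P\to V[k]$ is the composition of
$P\to P\otimes V^{*}\otimes V$ with $\eta\otimes\mathrm{id}_{V}$, for some
$\eta\colon P\otimes V^{*}\to\oo_{X}[k]$. So it is a Yoneda class. By Lemma
\ref{delta} and d\'evissage in $\bP$, the map
\[
\Hom_{D^{b}(\pp(X))}(\bP,\bQ)\to\Hom_{D(X)}(\real\bP,\real\bQ)
\]
is bijective for all $\bP$ when $\bQ$ is a shift of a vector bundle. It is
then bijective when $\bQ$ is a bounded complex of vector bundles, or a direct
summand of one. Every $\bQ$ is a direct summand of
$\bQ\otimes B\otimes B^{*}$, so by Proposition \ref{reduction} the functor is
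fully faithful. Its image is triangulated and contains the heart of a bounded
$t$-structure, so it is essentially surjective.
\end{proof}

\subsection{Proof of Theorem \ref{general}}\label{fin}

Propositions \ref{reduction} and \ref{beil} give the following statement.

\medskip
$(*)$ \textit{For every $K\in D(X)$, there is a nonzero vector bundle $B$
such that $K\otimes B$ is isomorphic to a bounded complex of vector bundles.}

\medskip
(i) We apply $(*)$ to a coherent sheaf $F$. The complex obtained is exact in
positive degrees, so its sheaf of cycles in degree zero is a vector bundle
$E$, which maps onto $F\otimes B$. Then $E\otimes B^{*}$ maps onto $F$. So
every coherent sheaf is a quotient of a vector bundle. We iterate, and the
$2n$-th syzygy sheaf is locally free.

\medskip
(ii) By (i), the first functor is an equivalence. For the second one, let $F$
and $F'$ be coherent sheaves and let $\eta\colon F\to F'[k]$ be a morphism in
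$D(X)$, with $k\geq2$. Complete it to a triangle
\[
F'[k-1]\to K\to F\xrightarrow{\ \eta\ }F'[k].
\]
This is the truncation triangle of $K$. By $(*)$, $K\otimes B$ is a bounded
complex of coherent sheaves for some $B$, so its truncation triangle comes
from $D^{b}(\Coh X)$. Thus $\eta\otimes\mathrm{id}_{B}$ is a Yoneda class for
the standard $t$-structure. By Lemma \ref{trace}, so is $\eta$. By Lemma
\ref{delta} and d\'evissage, $D^{b}(\Coh X)\to D(X)$ is an equivalence.

\medskip
(iii) This follows from (ii) by taking Grothendieck groups.

\medskip
(iv) We dualize a finite free resolution of $M$ and splice it with a finite
free resolution of $M^{*}$. We obtain a bounded complex $L$ of free
$\oo_{X,x}$-modules such that $M$ is the cokernel of
$(L^{1})^{*}\to(L^{0})^{*}$. The cohomology of $L$ has finite length, so $L$
defines an object of $D(X)$ supported at $x$. By (ii), this object is a
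bounded complex $\bA$ of vector bundles. Let $F$ be the cokernel of
$(A^{1})^{*}\to(A^{0})^{*}$. It is locally free outside $x$, where $\bA$ is
exact. The complexes $\bA_{x}$ and $L$ differ by contractible direct
summands, so $F_{x}$ and $M$ differ by free summands. \qed

\section{Appendix. Perverse coherent sheaves}\label{App}

Let $X$ be a compact complex manifold of dimension $2n$ whose proper analytic
subsets are finite. The $t$-structure below is an analytic version of the one
of Deligne, Arinkin and Bezrukavnikov \cite{AB}. Such $t$-structures were
used on generic tori by Meinhardt \cite{Me}.

\subsection{The $t$-structure}

\begin{definition}
An object of $D(X,\gamma)$ belongs to $\pD^{\leq m}$ if it has amplitude
$\leq m$ at almost all points and $\leq m+n$ at all points. It belongs to
$\pD^{\geq m}$ if it has amplitude $\geq m$ at almost all points and
$\geq m-n$ at all points. We put $\pD^{[a,b]}=\pD^{\geq a}\cap\pD^{\leq b}$.
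The objects of $\pp(X,\gamma)=\pD^{[0,0]}$ are the \emph{perverse sheaves}.
For trivial $\gamma$, we write $\pp(X)$.
\end{definition}

Duality exchanges $\pD^{\leq m}$ and $\pD^{\geq-m}$, and tensor products with
twisted vector bundles preserve these conditions. Vector bundles are
perverse. A complex with finite support lies in $\pD^{[a,b]}$ if and only if
its cohomology sheaves lie in degrees $[a+n,b+n]$. In particular, $M[-n]$ is
perverse for every coherent sheaf $M$ with finite support. An object of
$\pD^{\geq0}$ has no cohomology sheaves in negative degrees: the lowest one
would have finite support, and would give local cohomology in a degree less
than $n$.

\begin{proposition}
The pair $(\pD^{\leq0},\pD^{\geq0})$ is a bounded $t$-structure on
$D(X,\gamma)$.
\end{proposition}

\begin{proof}
Let $K\in\pD^{\leq0}$ and $L\in\pD^{\geq1}$. The complex $K^{\vee}\otimes L$
has amplitude $\geq1$ outside a finite set, and $\geq1-2n$ everywhere. By
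\eqref{restr}, $\Hom(K,L)=H^{0}(X,K^{\vee}\otimes L)=0$.

Now let $K$ be arbitrary. Put $K_{1}=\tau_{\geq1}K$ and
$K_{2}=(\tau_{\leq n-1}K_{1}^{\vee})^{\vee}$, so that $K_{2}\in\pD^{\geq1}$.
The fibre of the composition $K\to K_{1}\to K_{2}$ is an extension of
$(\tau_{\geq n}K_{1}^{\vee})^{\vee}$ by $\tau_{\leq0}K$. The first of these
complexes has finite support and lies in degrees $\leq n$. So both belong to
$\pD^{\leq0}$, and we have the truncation triangle of $K$. Boundedness is
clear.
\end{proof}

\subsection{Realization and Yoneda classes}

Let $\mathcal A$ be the heart of the perverse or of the standard
$t$-structure on $D(X,\gamma)$. By \cite[\S\,3.1]{BBD}, the category of
bounded complexes in $\mathcal A$ is equivalent to the subcategory of the
filtered derived category formed by the finitely filtered complexes whose
$i$-th graded piece lies in $\mathcal A[-i]$ for all $i$. Forgetting the
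filtration gives a $t$-exact functor
\[
\real\colon D^{b}(\mathcal A)\to D(X,\gamma)
\]
which is the identity on $\mathcal A$. Using the stupid filtration, we see
that the realization of a complex $\bA$ of vector bundles is $\bA$ itself,
and that $\real(\bA\otimes\bP)\simeq\bA\otimes\real\bP$, functorially in
$\bP$. In the same way, a complex $(M^{i})$ of sheaves with finite support is
functorially the realization of the complex of perverse sheaves which has
$M^{i+n}[-n]$ in degree $i$.

For $P,P'\in\mathcal A$, the induced map
\[
\rho^{k}\colon\Ext^{k}_{\mathcal A}(P,P')\to\Hom(P,P'[k])
\]
is bijective for $k\leq1$. For $k\geq1$, the elements of its image are called
\emph{Yoneda classes}. They are the compositions of $k$ morphisms of degree
one between objects of $\mathcal A$, so they are preserved by every
triangulated functor which preserves the hearts.

\begin{lemma}\label{trace}
Let $\eta\colon P\to P'[k]$, and let $B$ be a nonzero twisted vector bundle.
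If $\eta\otimes\mathrm{id}_{B}$ is a Yoneda class, so is $\eta$.
\end{lemma}

\begin{proof}
The morphism $\eta\otimes\mathrm{id}_{B\otimes B^{*}}$ is a Yoneda class. Its
composition with the unit $P\to P\otimes B\otimes B^{*}$ and the trace
$P'\otimes B\otimes B^{*}\to P'$ is $(\operatorname{rank}B)\,\eta$.
\end{proof}

\begin{lemma}\label{delta}
Fix $P'\in\mathcal A$. If $\rho^{k}$ is surjective for all $k$ and all $P$,
then it is bijective for all $k$ and all $P$.
\end{lemma}

\begin{proof}
We argue by induction on $k\geq 2$. Let $\xi\in\ker\rho^{k}$. There is an
exact sequence $0\to P_{2}\to P_{1}\to P\to0$ in $\mathcal A$ such that $\xi$
is the coboundary of a class $\xi_{2}\in\Ext^{k-1}_{\mathcal A}(P_{2},P')$.
The coboundary of $\rho^{k-1}\xi_{2}$ is zero, so this class extends to
$P_{1}$. As $\rho^{k-1}$ is bijective, $\xi_{2}$ extends to $P_{1}$, and
$\xi=0$.
\end{proof}

\end{document}
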